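\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\Box$\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\yz}{\widehat{yz}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Solve}{\mbox{\sc Solve}}

\begin{document}

\title{Weighted Matching and $f$-matching in Near-Linear Time\\
with Polynomially Small Error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The best-known approximation scheme for maximum weight matching in general
graphs takes time $\Ot(m/\eps)$ to come within a factor $1-\eps$ of optimum
(Duan and Pettie \cite{DP}). We remove the factor $1/\eps$ from the number of
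edges. Our algorithm is randomized and runs in time $\Ot(m+n/\eps^3)$ on a graph
of $n$ vertices and $m$ edges. So for fixed $\gamma>0$, a graph with
$m\ge n^{1+\gamma}$ can be matched in near-linear time with relative error
$n^{-\gamma/3}$. To our knowledge, near-linear time with polynomially small error
was previously known for weighted matching only on bipartite graphs.

The algorithm extends to maximum weight $f$-matchings of multigraphs, in time
$\Ot(m+\Phi/\eps^3)$ for $\Phi=\sum_v f(v)/2$. As a consequence, for integral
costs in $[0,C]$ we can find an $f$-matching of at least $(1-\eps)\Phi$ edges that
costs no more than the cheapest $f$-factor, in time
$\Ot((m+\Phi/\eps^6)\log 2C)$.

The algorithm solves $\Ot(1/\eps)$ small random subgraphs, using the dual
variables of each to change the sampling probabilities for the next. It reduces the
probability of an edge that has slack, besides increasing the probability of an edge
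that is violated. This lets us find all edges whose probability changes by a simple
partition refinement, which examines the average edge only a polylogarithmic number of times.
\end{abstract}

\section{Introduction}
\label{IntroSec}

Time bounds for matching are usually discovered for bipartite graphs and later
carried over to general graphs. Gabow's algorithm for $f$-factors \cite{G20} is one
of many steps in this program. For weighted matching the two cases are now far apart.
With $n$ vertices, $m$ edges and polynomially bounded integral weights, the
bipartite problem can be solved in time $\Ot(m+n^{1.5})$ \cite{BLN} and in time
$m^{1+o(1)}$ \cite{CKL}. For general graphs the scaling algorithms take time
$\Ot(m\sqrt n)$ \cite{GT,DPS}, and time $\Ot(m\sqrt\Phi)$ for an $f$-factor of $\Phi$
edges \cite{G20}. Recent preprints give time $m^{1+o(1)}$ \cite{OAI} and
$n^{2+o(1)}$ \cite{LLZ} for general graphs, but they treat cardinality matching.

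We ask how accurately the weighted problem can be solved in near-linear time. Call
a solution {\em $\eps$-approximate} if it has at least $1-\eps$ times the maximum
weight. The best-known approximation schemes have time bounds
\[
\begin{cases}
O(m\,\eps^{-1}\log \eps^{-1})&\text{for matching (Duan and Pettie \cite{DP})}\\
\Ot(m\,\eps^{-1})&\text{for $f$-matching (Huang and Pettie \cite{HP}).}
\end{cases}
\]
These are near-linear only when $1/\eps$ is polylogarithmic. We present randomized
algorithms with time bounds
\[
\begin{cases}
\Ot(m+n\,\eps^{-3})&\text{for matching (Theorem \ref{MainTheorem})}\\
\Ot(m+\Phi\,\eps^{-3})&\text{for $f$-matching (Theorem \ref{fMainTheorem}).}
\end{cases}
\]
The first bound is near-linear for every $\eps\ge (n/m)^{1/3}$. For example on a dense
graph it achieves error $n^{-1/3}$ in time $\Ot(n^2)$, where \cite{DP} takes time
$\Ot(n^{7/3})$.

This falls short of the natural goal, an exact algorithm with almost-linear time.
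We do not improve the exact bounds, and we improve \cite{DP} only when $m$ is
larger than roughly $n/\eps^2$.

Our starting point is Assadi's streaming algorithm \cite{A}, which follows the
reweighting scheme of Clarkson \cite{C}. It samples $\Ot(n/\eps)$ edges, solves the
matching problem on the sample, and doubles the sampling weight of each edge that
violates the resulting duals. It stops after $\Ot(1/\eps)$ rounds. Each round reads
every edge, so the time is at least $m/\eps$. Three difficulties arise in avoiding this.

\begin{quote}
The violated edges are hard to list. Even in the simplest case, the task is to list
the edges inside an arbitrary given vertex set. So we also act on edges that have
slack. A random threshold then turns the edges of interest into the edges crossing a
cut, and cuts can be handled by partition refinement.

Nearly every edge may have slack in every round, and we cannot afford to list them
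all. So each edge has a {\em level}, and an edge of level $j\ge0$ is considered only
with probability $2^{-j}$. Slack sends an edge to higher levels. We must show this
does not hide the edges of an optimum matching (Lemma \ref{DriftLemma}).

The $z$ values of blossoms are not described by our cuts. We dissolve every blossom
of more than about $1/\eps$ vertices. The remaining blossoms contain only
$O(n/\eps)$ edges, and these are examined individually when they cross a cut.
\end{quote}

The idea of changing sampling weights in both directions, and analyzing the changes
by a potential on the edges of an optimum solution, comes from the cardinality
algorithm of Li, Li and Zhang \cite{LLZ}. They attribute the underlying reweighting of
cuts to a maximum flow algorithm of Li. Their algorithm also disregards large blossoms,
and large blossoms are dissolved in \cite{DPS}. The algorithms of \cite{BLN,LLZ} locate
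changing edges using expander decompositions. We need only the classic rule of
processing the smaller half \cite{H}.

The paper is organized as follows. Section \ref{AlgSec} gives the algorithm for ordinary
matching. Section \ref{AnalysisSec} shows that it finds a good matching. Section
\ref{CreditSec} gives the data structure and bounds the time, proving Theorem
\ref{MainTheorem}. Section \ref{fSec} treats $f$-matchings and $f$-factors. Appendix
\ref{SolveApp} states the results of \cite{DP,HP} that we use and derives our
subroutines from them. Appendix \ref{ImplApp} gives low-level implementation details.

\paragraph*{Terminology}
A function applied to a set denotes the sum of its values on that set. In particular
$y(e)=y(u)+y(v)$ for an edge $e=uv$. The sets of edges with exactly one end and with
both ends in $B$ are $\delta(B)$ and $\gamma(B)$. We write $x^+=\max\{x,0\}$.
Logarithms have base two, and $\Ot$ hides factors polylogarithmic in $m$. Arithmetic
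on a weight takes constant time. We assume $m\ge2$ and no vertex of the input is
isolated, so $n\le 2m$.

\section{The matching algorithm}
\label{AlgSec}

Let $G=(V,E)$ be a simple graph with positive edge weights $w$, and let
$0<\eps\le 1/2$. We will find a $34\eps$-approximate matching. Dividing the given
$\eps$ by 34 then gives the desired accuracy.

\subsection*{Rounding the Weights}

Multiply the weights by a common factor so the largest is $m/\eps$. Round each weight
down to an integer, and then set all but its leading $1+\lceil\log 1/\eps\rceil$ bits to
zero. Discard the edges of weight zero. The first rounding reduces the weight of a
matching by at most $m$, which is at most $\eps$ times the optimum. The second reduces
each weight by at most an $\eps$ fraction. So it suffices to find a $32\eps$-approximate
matching for the new weights.

If $\eps<1/m$ we run the algorithm of \cite{DP} on the whole graph, in time
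$O(\eps^{-3})$. So assume $\eps\ge 1/m$. From now on $w$ denotes the new weights, and $m$
remains the original number of edges. The weights are integers in $[1,m^2]$, and the
number of distinct weights is
\begin{equation}
\label{qEqn}
q=O(\eps^{-1}\log m).
\end{equation}
Fix a maximum weight matching $M^*$ and let $W^*=w(M^*)$.

\subsection*{Dual Variables}

{\em Duals} consist of a value $y(v)\ge0$ for each vertex $v$, and a value $z(B)\ge 0$
for each set $B$ of a laminar family on $V$. We call these sets {\em blossoms}. Define
\[
\yz(e)=y(e)+z\{B: e\in\gamma(B)\}.
\]
An edge of $G$ is {\em violated} if $\yz(e)<w(e)$. It is {\em internal} if both ends
belong to one blossom. Thus $\yz(e)=y(e)$ unless $e$ is internal.

The algorithm deals with augmenting paths and blossoms only through the following
subroutine. Appendix \ref{SolveApp} derives it from \cite{DP}.

\begin{lemma}
\label{SolveLemma}
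For $H\subseteq E$, a routine $\Solve(H)$ runs in time $O((n+|H|)\,\eps^{-1}\log m)$
and returns a matching $M\subseteq H$ and duals with these properties.

(i) No edge of $H$ is violated.

(ii) Every matching $N$ of $G$ has $\yz(N)\le(1+3\eps)\,w(M)$.

(iii) At most $2n/\eps$ edges of $G$ are internal.
\end{lemma}

\subsection*{Overall Algorithm: The Sampling Loop}

The parameters are
\begin{equation}
\label{ParamEqn}
R=\lceil \eps^{-1}\log 2m\rceil,\qquad J=\lceil\log R\rceil,\qquad
\Lambda=\lceil c\,n\log m\rceil,\qquad \kappa=\Lambda R/m,
\end{equation}
where $c$ is a constant chosen in Lemma \ref{GoodLemma}. Each edge $e$ has an integral
{\em level} $j(e)\le J$, which may be negative. Its {\em mass} and its sampling
probability are
\[
\mu(e)=2^{-j(e)},\qquad p(e)=\min\{1,\kappa\,\mu(e)\}.
\]

Fix an orientation of each edge, and write $uv$ for an edge oriented from $u$ to $v$.
Given duals and a threshold $t\in(0,1)$, an edge $e=uv$ is
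\begin{equation}
\label{CrossEqn}
\begin{array}{ll}
\text{\em up-crossing}&\text{if }y(u)\ge t\,w(e)\text{ and }y(v)>(1-t)\,w(e),\\
\text{\em down-crossing}&\text{if }y(u)< t\,w(e)\text{ and }y(v)\le(1-t)\,w(e).
\end{array}
\end{equation}
In either case $e$ is {\em crossing}. A down-crossing edge has $y(e)<w(e)$, so it is
violated or internal. Fig.~\ref{AlgFig} gives the algorithm.

\begin{figure}[ht]
\begin{center}
\fbox{\begin{minipage}{.9\textwidth}
\begin{tabbing}
\hspace{20pt}\=\hspace{20pt}\=\kill
set every level to 0\\
for round $r=1,\ldots,R$\\
\>form the sample $H$, including each edge $e$ independently with probability $p(e)$\\
\>execute $\Solve(H)$, getting a matching $M_r$ and duals $y,z$\\
\>choose $t$ uniformly from $(0,1)$\\
\>independently choose $k\in\{0,\ldots,J\}$, with $\Pr[k\ge i]=2^{-i}$ for $0\le i\le J$\\
\>{\em promote} each up-crossing edge $e$ with $j(e)<k$: \ $j(e)\gets j(e)+1$\\
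\>{\em demote} each violated down-crossing edge $e$ with $j(e)\le k$: \ $j(e)\gets j(e)-1$\\
\>if $\mu(E)>2m$ then exit the loop\\
return the heaviest matching $M_r$
\end{tabbing}
\end{minipage}}
\end{center}
\caption{The sampling loop.}
\label{AlgFig}
\end{figure}

All edges share the same $t$ and $k$. The data structure depends on this. The
correlation does no harm, since the analysis uses $t$ and $k$ only through the
expectations for individual edges.

\section{Mass and height}
\label{AnalysisSec}

The analysis uses two functions of the levels. The first is mass. The total mass stays
small, so no edge sinks far below level 0. The second is height, defined below. In a round
where $M_r$ is far from optimum, the edges of $M^*$ lose height in expectation. These two
facts limit the number of such rounds.

\subsection*{Preparation}

Call $Y\subseteq E$ a {\em violation set} if it is the set of violated edges for some duals.

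\begin{lemma}
\label{CountLemma}
There are $2^{O(n\log m)}$ violation sets.
\end{lemma}

\begin{proof}
A laminar family on $V$ has at most $2n$ sets. It can be specified by the parent
pointers of a forest on $3n$ nodes. So there are at most $(3n+1)^{3n}$ families. Fix one
of them. The duals are then a point of $\mathbb R^d$, $d\le 3n$, and each edge is
violated on an open halfspace.

Choose one point for each violation set that occurs. Shrink all the halfspaces by a
small amount, so no chosen point changes sides or lies on a boundary. The chosen points
now lie in distinct regions of an arrangement of at most $m$ hyperplanes. There are at most
$\sum_{i\le d}\binom mi\le(m+1)^{3n}$ regions.
\end{proof}

Consider the start of a round. For a violation set $Y$ let
$Y^\circ=\{e\in Y: p(e)<1\}$. The sample $H$ is {\em good} if every violation set $Y$
satisfies
\begin{equation}
\label{GoodEqn}
\mu(Y^\circ)\ge m/R\quad\Longrightarrow\quad |Y^\circ\cap H|\ge\Lambda/2.
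\end{equation}

\begin{lemma}
\label{GoodLemma}
For a sufficiently large constant $c$, and for any values of the levels, the sample is
good with probability at least $1-1/(8R)$.
\end{lemma}

\begin{proof}
Suppose $\mu(Y^\circ)\ge m/R$. Then $|Y^\circ\cap H|$ is a sum of independent indicators
with mean $\kappa\,\mu(Y^\circ)\ge\Lambda$. By the Chernoff bound it is less than
$\Lambda/2$ with probability at most $e^{-\Lambda/8}$. Take a union bound using Lemma
\ref{CountLemma}, and note that $\log 8R=O(\log m)$.
\end{proof}

For the analysis we terminate the algorithm as soon as it draws a sample that is not
good. Call this the {\em stopped run}. By Lemma \ref{GoodLemma} it is identical to the
actual run with probability at least $7/8$.

\begin{lemma}
\label{MassLemma}
In each completed round of the stopped run, the violated edges have total mass at most $m/R$.
Throughout the stopped run $\mu(E)\le 2m$ and every level is at least $-\log 2m$.
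\end{lemma}

\begin{proof}
Let $Y$ be the set of edges violated in the round. Lemma \ref{SolveLemma}(i) gives
$Y\cap H=\emptyset$. Every edge with $p(e)=1$ is in $H$, so $Y=Y^\circ$. Now
\eqref{GoodEqn} gives $\mu(Y)<m/R$.

The mass of an edge increases only in a demotion, which doubles it. Only violated edges are
demoted. So a round increases $\mu(E)$ by at most $m/R$. Initially $\mu(E)\le m$, and so
$\mu(E)\le2m$ throughout. In particular every edge has $2^{-j(e)}\le 2m$.
\end{proof}

Thus if every sample is good, all $R$ rounds are executed.

\subsection*{The analysis}

Define the {\em height} of level $j$ by
\[
h(j)=\begin{cases} j&j\le 0\\ 2^{j+1}-2&j\ge 0.\end{cases}
\]
An edge can move between levels $j-1$ and $j$, in either direction, only when $k\ge j$.
Heights are chosen to cancel the probability of this event:
\begin{equation}
\label{CancelEqn}
\Pr[k\ge j]\,\bigl(h(j)-h(j-1)\bigr)=1\qquad\text{for every integer }j\le J.
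\end{equation}

\begin{lemma}
\label{DriftLemma}
Fix the levels and the duals of a round. Let $\Delta(e)$ be the change in $h(j(e))$
during that round. Taking the expectation over $t$ and $k$,
\[
w(e)\,\Ex[\Delta(e)]\le \yz(e)-w(e).
\]
\end{lemma}

\begin{proof}
For $e=uv$ let
\[
a=\min\{y(u)/w(e),\,1\},\qquad b=1-\min\{y(v)/w(e),\,1\}.
\]
By \eqref{CrossEqn}, $e$ is up-crossing iff $b<t\le a$, and down-crossing iff $a<t\le b$.
These events have probabilities $(a-b)^+$ and $(b-a)^+$. Also
\begin{equation}
\label{abEqn}
a-b\le y(e)/w(e)-1\le \yz(e)/w(e)-1.
\end{equation}

Apply \eqref{CancelEqn} and the independence of $t$ and $k$. Promotion contributes
$(a-b)^+$ to $\Ex[\Delta(e)]$ if $j(e)<J$, and 0 if $j(e)=J$. Demotion contributes
$-(b-a)^+$ if $e$ is violated, and 0 otherwise.

\smallskip
\noindent{\bf Case} {\em $e$ is violated}:
Then $\Ex[\Delta(e)]\le (a-b)^+-(b-a)^+=a-b$, and \eqref{abEqn} gives the lemma.

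\smallskip
\noindent{\bf Case} {\em $e$ is not violated}:
Then $\Ex[\Delta(e)]\le (a-b)^+$. The right-hand side of \eqref{abEqn} is nonnegative,
so it is at least $(a-b)^+$.
\end{proof}

\begin{lemma}
\label{QualityLemma}
The probability that every sample is good and yet the returned matching weighs less than
$(1-32\eps)W^*$ is at most $1/8$.
\end{lemma}

\begin{proof}
Let $g_r$ be 1 if the first $r$ samples are good and 0 otherwise. Let
$\lambda_r=1-w(M_r)/W^*$ when $g_r=1$, and $\lambda_r=0$ otherwise. So
$0\le\lambda_r\le1$. In the stopped run consider the quantity
\[
Q=\sum_{e\in M^*}w(e)\,h(j(e)).
\]
Initially $Q=0$. Lemma \ref{MassLemma} shows that $Q\ge -W^*\log 2m$ always holds.

Condition on everything preceding the choice of $t$ and $k$ in round $r$. If $g_r=0$ then
$Q$ does not change. If $g_r=1$, Lemmas \ref{DriftLemma} and \ref{SolveLemma}(ii) show the
expected change in $Q$ is at most
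\[
\yz(M^*)-W^*\le(1+3\eps)\,w(M_r)-W^*\le(3\eps-\lambda_r)\,W^*.
\]
Summing over the rounds gives $-\log 2m\le 3\eps R-\sum_r\Ex[\lambda_r]$. Since
$\log 2m\le\eps R$,
\[
\Ex\Bigl[\frac1R\sum_{r=1}^R\lambda_r\Bigr]\le4\eps.
\]
In the event of the lemma every $\lambda_r$ exceeds $32\eps$. Markov's inequality
completes the proof.
\end{proof}

\section{The credit system}
\label{CreditSec}

It remains to find the edges that are promoted or demoted. In each round a data structure
{\em reports} all crossing edges of level at most $k$. We inspect each reported edge and
change its level if Fig.~\ref{AlgFig} says to. We first count the reports, and then show how
the reports pay for the data structure.

\begin{lemma}
\label{ReportLemma}
The expected number of reports in the stopped run is $O(mJ+nR/\eps)$.
\end{lemma}

\begin{proof}
There are four types of reported edges.

\smallskip
\noindent{\bf Case} {\em down-crossing and violated}:
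These reports are the demotions. Every edge has $\Pr[k\ge j(e)]\le\mu(e)$. So by Lemma
\ref{MassLemma} a round has at most $m/R$ demotions in expectation. The expected total is
at most $m$.

\smallskip
\noindent{\bf Case} {\em down-crossing and not violated}:
These edges are internal. By Lemma \ref{SolveLemma}(iii) there are at most $2n/\eps$ in a
round.

\smallskip
\noindent{\bf Case} {\em up-crossing, at level $J$}:
These edges are reported only when $k=J$, which has probability $2^{-J}\le1/R$. The
expected total is at most $m$.

\smallskip
\noindent{\bf Case} {\em up-crossing, at a level $j<J$}:
Such an edge is reported when $k\ge j$ and promoted when $k\ge j+1$. We have
$\Pr[k\ge j]\le2\Pr[k\ge j+1]$, and $k$ is independent of the levels, the duals and $t$.
So the expected number of these reports is at most twice the expected number of promotions.
A level starts at 0 and never exceeds $J$. Hence the promotions outnumber the demotions by at
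most $mJ$. The expected total is at most $2m(J+1)$.
\end{proof}

\subsection*{Groups and pieces}

A reported edge is deleted from the data structure. It is inserted again at the end of the
round, whether or not its level has changed. Initially all edges are inserted in ``round 0''.

The edges inserted in the same round, with the same weight and the same level, form a
{\em group}. A group can lose edges but never gains any. By \eqref{qEqn} and Lemma
\ref{MassLemma}, the number of groups in the stopped run is at most
\begin{equation}
\label{GroupEqn}
(R+1)\,q\,(J+1+\log 2m)=O(\eps^{-2}\log^3m).
\end{equation}

A group is stored as a bipartite graph on its own {\em nodes}. An edge $uv$ joins a left
node for $u$ to a right node for $v$. So a group has at most $2n$ nodes. Its nodes are
partitioned into {\em pieces}, and every edge of the group has both ends in one piece. A new
group consists of a single piece. Each node has an adjacency list and records its degree.

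In a round we process each group of level at most $k$. Let $\omega$ be the weight of its
edges. Color the left node of $u$ red if $y(u)\ge t\omega$. Color the right node of $v$ red
if $y(v)\le(1-t)\omega$. Color all other nodes blue. By \eqref{CrossEqn} an edge is crossing
iff its two nodes have different colors. Execute Fig.~\ref{SplitFig} on each piece of the group.

\begin{figure}[ht]
\begin{center}
\fbox{\begin{minipage}{.9\textwidth}
\begin{tabbing}
let $S$ be the color class of the piece that has smaller total degree\\
scan the adjacency lists of the nodes of $S$\\
report and delete each scanned edge that leaves $S$\\
replace the piece by its nonempty color classes
\end{tabbing}
\end{minipage}}
\end{center}
\caption{Splitting a piece.}
\label{SplitFig}
\end{figure}

Every crossing edge of the piece has exactly one end in $S$, so precisely these edges are
reported. Every remaining edge has both ends in one of the new pieces. Thus the data
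structure is correct.

\subsection*{The credit system}

One credit pays for constant time. We maintain this invariant:

\begin{quote}
An edge in a piece of $s$ edges has at least $1+\lfloor\log s\rfloor$ credits.
\end{quote}

An insertion establishes the invariant by giving the edge $1+\lfloor\log m\rfloor$ credits.
Consider splitting a piece of $s$ edges. Its total degree is $2s$, so $S$ has total degree at
most $s$. Hence at most $s/2$ edges have both ends in $S$. Each scanned edge spends one credit.
A scanned edge that leaves $S$ is deleted, so it needs no more credits. Any other scanned edge is
now in a piece of at most $s/2$ edges, so it still satisfies the invariant. An unscanned edge
spends nothing and its piece does not grow.

So all the scanning uses time $O(\log m)$ per insertion. The rest of the processing of a
group is coloring nodes, adding their degrees and forming the new pieces. This takes time
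$O(n)$ per group per round.

\paragraph*{The time bound}
We add up the expected time for the stopped run.

By Lemma \ref{ReportLemma} there are $O(mJ+nR/\eps)$ insertions and reports in expectation.
Each uses time $O(\log m)$, including its credits (see Appendix \ref{ImplApp}).

By \eqref{GroupEqn} the work on nodes totals
$O(nR\,\eps^{-2}\log^3m)=O(n\,\eps^{-3}\log^4m)$.

By Lemma \ref{MassLemma} a sample has expected size at most
$2\kappa m=2\Lambda R=O(n\,\eps^{-1}\log^2m)$. So drawing the samples and executing \Solve\
uses expected time $O(n\,\eps^{-2}\log^3m)$ per round, and $O(n\,\eps^{-3}\log^4m)$ in all.

Thus the expected time is at most a quantity $T=O(mJ\log m+n\,\eps^{-3}\log^4m)$. We abort the
actual run if it exceeds time $8T$, returning the empty matching. There are three ways to fail.
Some sample may not be good, the stopped run may exceed time $8T$, or the event of Lemma
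\ref{QualityLemma} may occur. Each has probability at most $1/8$. If none occurs the returned
matching is $34\eps$-approximate for the given weights. Rescaling $\eps$ gives our main result.

\begin{theorem}
\label{MainTheorem}
For any graph with positive edge weights and any $0<\eps\le1/2$, the algorithm runs in time
\[
O\bigl(m\log m\,\log(\eps^{-1}\log m)+n\,\eps^{-3}\log^4m\bigr)
\]
and returns a matching. With probability at least $1/2$ this matching has at least $1-\eps$
times the maximum weight.\hfill$\Box$
\end{theorem}

Taking the best of $i$ independent runs reduces the failure probability to $2^{-i}$.

\section{\boldmath $f$-matchings and $f$-factors}
\label{fSec}

Let $G$ be a multigraph without loops, and let $f$ be a positive integral function on $V$. An
{\em $f$-matching} is a set of edges giving each vertex $v$ degree at most $f(v)$. It is an
{\em $f$-factor} if every degree equals $f(v)$. Let $\Phi=f(V)/2$. Thus $n\le2\Phi$, and an
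$f$-matching has at most $\Phi$ edges.

\subsection{Difficulties introduced by degree constraints}

There are two new issues. First, a blossom with few vertices can contain many parallel edges.
We keep only the $\min\{f(u),f(v)\}$ heaviest edges joining each pair $u,v$, which does not
change the optimum. Every vertex set $B$ then has
\begin{equation}
\label{ParallelEqn}
|\gamma(B)|\le|B|\,f(B).
\end{equation}
So it suffices to measure the size of a blossom by $f(B)$.

Second, the duals for $f$-matching have terms that belong to individual edges. A matched edge
may have a dual variable of its own, and a blossom $B$ contributes to the edges of a set
$I(B)\subseteq\delta(B)$ as well as to $\gamma(B)$ \cite{G20}. We keep the definitions of $\yz$
and of violated edges from Section \ref{AlgSec}. The edges that have additional terms are
collected in a small {\em exempt} set $X$. Appendix \ref{SolveApp} derives the following
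from \cite{HP}.

\begin{lemma}
\label{fSolveLemma}
For $H\subseteq E$, a routine $f\text{-}\Solve(H)$ runs in time $\Ot((n+|H|)/\eps)$ and returns
an $f$-matching $M\subseteq H$, duals, and a set $X\subseteq H$ of at most $5\Phi$ edges, with
these properties.

(i) Every violated edge of $H$ belongs to $X$.

(ii) Every $f$-matching $N$ of $G$ has $\yz(N-X)+w(N\cap X)\le(1+3\eps)\,w(M)$.

(iii) At most $2n/\eps$ edges of $G$ are internal.
\end{lemma}

\subsection{The algorithm and its analysis}

The weights are rounded as before. If $\eps<1/m$ we run the algorithm of \cite{HP} on the whole
graph. Otherwise we make three changes to Fig.~\ref{AlgFig}. We call $f$-\Solve\ instead of \Solve.
We set $\Lambda=\lceil c\,\Phi\log m\rceil$, for a sufficiently large constant $c>10$. Finally, an
edge that is exempt in a round is neither promoted nor demoted in that round.

\begin{theorem}
\label{fMainTheorem}
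For any loopless multigraph with positive edge weights and any $0<\eps\le1/2$, the algorithm runs
in time $\Ot(m+\Phi/\eps^3)$ and returns an $f$-matching. With probability at least $1/2$ it has
at least $1-\eps$ times the maximum weight.
\end{theorem}

\begin{proof}
We check each step of Sections \ref{AnalysisSec} and \ref{CreditSec}, with $M^*$ a maximum weight
$f$-matching. Lemma \ref{CountLemma} is unchanged. Lemma \ref{GoodLemma} holds since $n\le2\Phi$.

For Lemma \ref{MassLemma} let $Y$ be the set of edges violated in a round whose sample is good.
Then $|Y^\circ\cap H|\le|X|\le 5\Phi<\Lambda/2$. So \eqref{GoodEqn} gives $\mu(Y^\circ)<m/R$. An
edge of $Y-X$ is not in $H$, so it is in $Y^\circ$. Hence $\mu(Y-X)<m/R$. Only edges of $Y-X$ are
demoted, so the bounds on total mass, levels and demotions follow as before.

Lemma \ref{DriftLemma} holds for every edge not in $X$, and the edges of $X$ do not move. By Lemma
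\ref{fSolveLemma}(ii) the expected change in $Q$ in round $r$ is at most
\[
\yz(M^*-X)-w(M^*-X)\le(1+3\eps)\,w(M_r)-W^*.
\]
This is the inequality used in Lemma \ref{QualityLemma}, so that lemma holds.

The proof of Lemma \ref{ReportLemma} bounds the reports of edges that are not exempt. Exempt edges
add at most $5\Phi R$ reports. The data structure and its credit system are unchanged. A sample has
expected size at most $2\Lambda R=\Ot(\Phi/\eps)$, so the calls to $f$-\Solve\ use expected time
$\Ot(\Phi/\eps^3)$. The time limit is imposed as before.
\end{proof}

For $f$-factors the error can be placed entirely on the degree constraints, so that nothing is
lost in cost.

\begin{corollary}
\label{FactorCor}
Let the edges have integral costs in $[0,C]$, $C\ge1$. Suppose $G$ has an $f$-factor, and let $C^*$
be the minimum cost of one. In time $\Ot((m+\Phi/\eps^6)\log 2C)$ one can find, with probability
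at least $1/2$, an $f$-matching that has at least $(1-\eps)\Phi$ edges and costs at most $C^*$.
\end{corollary}

\begin{proof}
Let $\eta=\eps/10$. First suppose $\eta\Phi<1$. Keep the $\min\{f(u),f(v)\}$ cheapest edges joining
each pair $u,v$. By \eqref{ParallelEqn} at most $4\Phi^2$ edges remain, and the exact algorithm of
\cite{G20} runs within the time bound. So assume $\eta\Phi\ge1$. Let
$s=\lceil(1-\eps)\Phi\rceil$, so $s\le(1-9\eta)\Phi$.

Apply Theorem \ref{fMainTheorem} with accuracy $\eta^2$ to the following instances. One instance
consists of the edges of cost zero, with unit weights. There is another for each value
$\lambda=2^i/(\eta\Phi)$, $0\le i\le\lceil\log\Phi C\rceil$. It consists of the edges costing less
than $\lambda$, with weights $\lambda-{\rm cost}(e)$. From each result having at least $s$ edges,
keep the $s$ cheapest edges. Return the cheapest set so obtained.

If $C^*=0$ the first instance suffices. Otherwise some $\lambda$ has
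$C^*\le\lambda\eta\Phi\le2C^*$. The optimum weight for this $\lambda$ lies between
$\lambda\Phi-C^*$ and $\lambda\Phi$. So with probability at least $1/2$ the result $M$ has weight at
least $\lambda\Phi-C^*-\eta^2\lambda\Phi$. Equivalently
\[
{\rm cost}(M)+\lambda(\Phi-|M|)\le C^*+\eta^2\lambda\Phi\le(1+2\eta)\,C^*.
\]
Both terms on the left are nonnegative. Hence ${\rm cost}(M)\le(1+2\eta)C^*$ and
$\Phi-|M|\le(1+2\eta)\eta\Phi\le2\eta\Phi$. So $M$ has at least $s$ edges, and the $s$ cheapest cost
at most
\[
\frac{1-9\eta}{1-2\eta}\,(1+2\eta)\,C^*\le C^*.
\]
\end{proof}

\appendix

\section{Solving a sample}
\label{SolveApp}

\subsection*{Matching}

We use the scaling algorithm of Duan and Pettie \cite[Section 3]{DP}, in the version that keeps
every edge in every scale. Its relaxed complementary slackness conditions give the following,
after rescaling its accuracy parameter by a constant.

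\begin{quote}
For integral weights in $[1,W]$ and $0<\beta<1$, the algorithm runs on $H$ in time
$O((n+|H|)\beta^{-1}\log 2W)$. It ends with a matching $M$ and duals, where each blossom $B$ has odd
size and contains $(|B|-1)/2$ edges of $M$, and $y$ is zero on free vertices. Every edge of $H$ has
$\yz(e)\ge(1-\beta)w(e)$, and every edge of $M$ has $\yz(e)\le(1+\beta)w(e)$.
\end{quote}

\noindent{\bf Proof of Lemma \ref{SolveLemma}:}
Take $\beta=\eps/3$ and divide the duals by $1-\beta$. Now no edge of $H$ is violated. Define
\[
D=y(V)+\sum_Bz(B)\,(|B|-1)/2.
\]
Then $D=\yz(M)\le\frac{1+\beta}{1-\beta}\,w(M)\le(1+\eps)\,w(M)$.

Dissolve each blossom $B$ having $|B|>1+1/\eps$. That is, add $z(B)/2$ to $y(v)$ for every $v\in B$,
and discard $B$. One traversal of the laminar family does this for all such blossoms. No value
$\yz(e)$ decreases, so (i) holds. Dissolving $B$ increases $D$ by
$z(B)/2\le\eps\,z(B)(|B|-1)/2$. So the new value of $D$ is at most
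$(1+\eps)^2w(M)\le(1+3\eps)\,w(M)$.

A matching $N$ of $G$ has at most one edge at each vertex, and at most $(|B|-1)/2$ edges in each
blossom $B$. Thus $\yz(N)\le D$, which is (ii). The maximal blossoms are disjoint and each has at
most $1+1/\eps$ vertices. Since $G$ is simple, each vertex is on at most $1/\eps$ internal edges.
This gives (iii).\hfill$\Box$

\subsection*{\boldmath $f$-matching}

Here a blossom $B$ comes with a set $I(B)\subseteq\delta(B)\cap H$. Define
\[
b(B)=\Bigl\lfloor\frac{f(B)+|I(B)|}2\Bigr\rfloor,\qquad
\pi(e)=\yz(e)+z\{B: e\in I(B)\}.
\]
We use the corresponding scaling algorithm of Huang and Pettie \cite{HP}. Its approximate
complementary slackness conditions give the following.

\begin{quote}
For integral weights polynomial in $m$ and $0<\beta<1$, the algorithm runs on $H$ in time
$\Ot((n+|H|)/\beta)$. It ends with an $f$-matching $M$ and duals. For each blossom $B$, the set
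$I(B)$ has at most one unmatched edge, and $M$ has exactly $b(B)$ edges in $\gamma(B)\cup I(B)$.
Also $y(v)=0$ when $v$ has degree less than $f(v)$ in $M$. Every edge of $H-M$ has
$\pi(e)\ge(1-\beta)w(e)$, and every edge of $M$ has $\pi(e)\le(1+\beta)w(e)$.
\end{quote}

\noindent{\bf Proof of Lemma \ref{fSolveLemma}:}
Take $\beta=\eps/3$ and divide the duals by $1-\beta$. Let $X$ be the union of $M$ and all the sets
$I(B)$. There are at most $2n$ blossoms, so $|X|\le\Phi+2n\le5\Phi$. Let $u(e)=(w(e)-\pi(e))^+$ for
$e\in M$, and $u(e)=0$ for other edges. Then
\begin{equation}
\label{fCoverEqn}
\pi(e)+u(e)\ge w(e)\ \text{ for }e\in H,\qquad \pi(e)+u(e)=\yz(e)\ \text{ for }e\in E-X.
\end{equation}
Define
\[
D=\sum_vf(v)\,y(v)+\sum_Bz(B)\,b(B)+u(E).
\]
The stated conditions give $D=\pi(M)+u(M)=\sum_{e\in M}\max\{\pi(e),w(e)\}\le(1+\eps)\,w(M)$.

Dissolve each blossom $B$ having $f(B)>1+1/\eps$. That is, add $z(B)/2$ to $y(v)$ for $v\in B$ and to
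$u(e)$ for $e\in I(B)$, and discard $B$. (The values $u$ are needed only for this proof.) The set $X$
is left unchanged. No value $\pi(e)+u(e)$ decreases, and \eqref{fCoverEqn} is preserved. Since
$b(B)\ge(f(B)-1)/2\ge1/(2\eps)$, dissolving $B$ increases $D$ by at most
$z(B)/2\le\eps\,z(B)\,b(B)$. So now $D\le(1+3\eps)\,w(M)$.

Property (i) is immediate from \eqref{fCoverEqn}. For (ii) let $N$ be an $f$-matching of $G$. Adding
the inequalities $2|N\cap\gamma(B)|+|N\cap I(B)|\le f(B)$ and $|N\cap I(B)|\le|I(B)|$ shows that $N$
has at most $b(B)$ edges in $\gamma(B)\cup I(B)$. Hence $\pi(N)+u(N)\le D$. Since $X\subseteq H$,
\eqref{fCoverEqn} shows the left-hand side is at least $\yz(N-X)+w(N\cap X)$.

For (iii), summing \eqref{ParallelEqn} over the maximal blossoms shows there are at most
$n(1+1/\eps)\le2n/\eps$ internal edges.\hfill$\Box$

\section{Implementation details}
\label{ImplApp}

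\paragraph*{Sampling}
The edges of each level are kept in an array. An edge is removed by overwriting it with the last
entry. All edges of a level have the same probability, so we sample them by jumping through the
array in geometrically distributed steps. Such steps can be generated exactly in expected time
$O(\log m)$ \cite{BF}. Drawing $H$ thus takes expected time $O((\Ex|H|+\log m)\log m)$. The sizes of
the arrays also give $\mu(E)$.

\paragraph*{The threshold}
In a round, $t$ is only compared with the numbers $y(v)/\omega$ and $1-y(v)/\omega$, for $v$ a vertex
and $\omega$ a weight. There are at most $2nq$ of these. We generate the bits of $t$ until all the
comparisons are determined. This takes $O(\log m)$ bits in expectation.

\paragraph*{Reports and insertions}
To test whether a reported edge is violated we find the smallest blossom containing both its ends.
This is a nearest common ancestor query in the laminar family. Each blossom stores the sum of $z$
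over itself and its ancestors. So the test takes time $O(\log m)$, after $O(n\log m)$ preprocessing
in each round.

At the end of a round the reported edges are sorted by weight, level and ends, to form the new groups
and their nodes. This takes time $O(\log m)$ per edge. Adjacency lists are doubly linked, and the two
occurrences of an edge point to each other, so a deletion takes constant time.

\end{document}
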